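\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[2]

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Coeff}{Coeff}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
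\newcommand{\cY}{\mathcal Y}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\sH}{\mathsf H}
\newcommand{\sX}{\mathsf X}
\newcommand{\sk}{\mathsf k}
\newcommand{\ba}{\mathbf a}

\title[The elliptic genus in arbitrary rank]{On the Elliptic Genus of Moduli Spaces of Sheaves of Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The formula of Dijkgraaf, Moore, Verlinde and Verlinde gives the elliptic genus of the moduli spaces of sheaves of rank one on a surface. We extend it to every rank $r$, for all smooth projective surfaces $S$ with $b_1=0$ and $p_g>0$. If $\cM$ is a Gieseker moduli space of virtual dimension $d$ without strictly semistable sheaves, its virtual elliptic genus is the coefficient of $p^{d/2}$ in
\[
r^{2-\chi}\,\sH^{\chi}\,\sB_r^{K^2}\sum_{a_1,\dots,a_{r-1}}\ \prod_{j}e^{2\pi i\,ja_jc_1/r}\SW(a_j)\,\sA_j^{K\kappa_j}\prod_{i<j}\sC_{ij}^{\kappa_i\kappa_j/4}.
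\]
Here $\chi=\chi(\cO_S)$, $\kappa_j=2a_j-K$, and $\sH$ is the Borcherds product known from rank one. The series $\sA_j$, $\sB_r$ and $\sC_{ij}$ are given explicitly in terms of a curve of genus two and its prime form.
\end{abstract}

\maketitle

\section{Introduction}

The Hilbert scheme $S^{[n]}$ of a surface is a moduli space of sheaves of rank one. Its elliptic genus is given by an infinite product, found in~\cite{DMVV} and proved by Borisov and Libgober~\cite{BL}. Nieper-Wi\ss kirchen~\cite{NW} deduced from it the elliptic genus of the generalised Kummer varieties. By deformation equivalence (see~\cite{Yos}), these two formulas also cover sheaves of higher rank on K3 and abelian surfaces. This leaves the question of what replaces them when the canonical class is not trivial.

Let $(S,H)$ be a smooth polarised complex surface with $b_1=0$ and $p_g>0$. Let $\cM$ be the moduli space of Gieseker semistable sheaves of rank $r$ with Chern classes $c=c_1$ and $c_2$, and assume that all of these sheaves are stable. In general $\cM$ is singular, but it has a virtual class of dimension
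\[
d=2rc_2-(r-1)c^2-(r^2-1)\chi(\cO_S),
\]
and hence a virtual elliptic genus $\Ell(\cM)$ (see~\cite{Moc,FG}).

G\"ottsche and Kool~\cite{GK2} conjectured a formula for $\Ell(\cM)$ in rank two. It refines a prediction of Vafa and Witten~\cite{VW,GK1} for the Euler characteristic. There are also explicit conjectures for the $\chi_y$-genus up to rank four and for the Euler characteristic up to rank five, and a conjecture on the shape of such formulas in every rank~\cite{GK3,GKL}. According to~\cite{GKMT}, Joyce has announced a proof of the latter. For recent work on the related Vafa--Witten invariants see~\cite{AKL,Upl}. For the elliptic genus in rank $r\ge3$ we know of no explicit formula in the literature, even a conjectural one.

Our main result, Theorem~\ref{thm:main}, determines $\Ell(\cM)$ in every rank. Its statement needs only Theorem~\ref{thm:BL} and Definition~\ref{def:curve}. The three variables of the rank one formula are the periods of a curve of genus two. Dividing its Jacobian by a cyclic group of order $r$ identifies $r-1$ pairs of points of the curve, and the answer is expressed through the prime form at these points.

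We start from Mochizuki's formula, which we solve in Section~2. The idea of moving a residue along a rational curve is due to G\"ottsche, Nakajima and Yoshioka~\cite{GNY}, who used it for Donaldson invariants of rank two. In rank one we use Nekrasov's $qq$-character equation~\cite{Nek}. Its leading order solution is that of~\cite{MN}, and we expand it as one does for matrix models~\cite{CE}. Section~3 treats an arbitrary complex genus, and Section~4 evaluates the result for the elliptic genus. The construction of the curve from a slit torus is taken from the physics literature~\cite{HIV,BH}.

Throughout, $K=K_S$, $\chi=\chi(\cO_S)$ and $\zeta=e^{2\pi i/r}$. We write $e_S=12\chi-K^2$ for the Euler number. Degree four classes on $S$ are identified with numbers, and the sign $\oint$ includes the factor $1/2\pi i$.

\section{Descendent integrals}

\subsection{Mochizuki's formula}
Let $F$ be a K-theory class on $T\times S$, and let $\pi$ be the projection to $T$. For a power series $h$ we define $\tr h(F)$ by linearity from $\tr x^n(F)=n!\ch_n(F)$. A \emph{potential} is a polynomial $V=V^0+V^2+V^4\pt\in H^*(S,\C)[x]$. The class $[V,F]:=\pi_*\tr V(F)$ depends only on
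\[
U=-(V^0)'',\qquad A=(V^2)'-\tfrac12KU,\qquad B=V^4+\chi U,
\]
and we write $V=(U,A,B)$. By Grothendieck--Riemann--Roch, for $G\in K(S)$,
\begin{equation}\label{eq:GRR}
\tr h(\pi_!(F\otimes G))=[V,F]\quad\text{with}\quad V=\bigl(-\rk G,\ c_1(G),\ \chi(G)-\chi\rk G\bigr)\,h .
\end{equation}
A \emph{descendent polynomial} is a polynomial $P(F)$ in the symbols $[V,F]$. A linear form $J$ on these polynomials is determined by the values $J(V):=J(e^{[V,F]})$ on \emph{nilpotent} potentials, that is, those with coefficients in the maximal ideal of a local Artinian algebra.

We write $Fe^\lambda$ for the class with Chern character $\ch(F)e^\lambda$. Euler classes $\eu$ involving $\lambda$ are expanded in $\lambda^{-1}$, and $\Res_\lambda$ is the coefficient of $\lambda^{-1}$.

The Seiberg--Witten invariants $\SW(a)$, $a\in H^2(S,\Z)$, are known (see~\cite{FM}). They satisfy $\SW(K-a)=(-1)^\chi\SW(a)$ and vanish unless $a^2=aK$. For minimal $S$, the sum $\sum\SW(a)e^a$ equals
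\begin{equation}\label{eq:SW}
1,\qquad(1-e^{\mathfrak f})^{\chi-2}\prod_i\bigl(1+e^{\mathfrak f_i}+\dots+e^{(m_i-1)\mathfrak f_i}\bigr),\qquad 1+(-1)^\chi e^K,
\end{equation}
according as $S$ is a K3 surface, elliptic with fibre $\mathfrak f$ and multiple fibres $m_i\mathfrak f_i$, or of general type. A blow-up with exceptional class $E$ multiplies the sum by $1+e^E$.

Let $\alpha=(r,c,c_2)$ with $c$ algebraic, and let $\cI_n$ be the universal ideal sheaf on $S^{[n]}\times S$. Given linear forms $J_{\check\alpha}$ for the classes $\check\alpha=\alpha-[\cI_n(a)]$ of rank $r-1$, put
\begin{multline*}
\mathcal R_\alpha(P;J)=-\sum_{a,\,n\ge0}\SW(a)\Res_\lambda J_{\check\alpha}\int_{S^{[n]}}\eu(\cO(a)^{[n]})\,P(\cI_n(a)+Fe^\lambda)\\
\times\frac{\eu R\mathcal Hom_\pi(\cI_n(a),Fe^\lambda)\ \eu R\mathcal Hom_\pi(Fe^\lambda,\cI_n(a))}{\eu\pi_!(Fe^\lambda)} ,
\end{multline*}
where $J_{\check\alpha}$ acts on the descendents of $F$. Put also
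\[
P^\sharp(F)=\lambda(F)^{\chi(\alpha)-1}P(Fe^{-\lambda(F)}),\qquad\lambda(F)=[x\,\pt,F]/r .
\]

\begin{thm}[Mochizuki]\label{thm:moc}
For $r=1$ let $I_\alpha(P)=\int_{S^{[c_2]}}P(\cI_{c_2}(c))$. For $r>1$ and $\chi(\alpha)>(r-2)\chi$ let $I_\alpha(P)=\mathcal R_\alpha(P^\sharp;I)$. After twisting $\alpha$ by a large multiple of $H$, we have
\[
\int_{[\cM]^{\vir}}P(\cE)=I_\alpha(P)
\]
for every $P$ that is invariant under twists by line bundles. Here $\cE$ is the universal sheaf.
\end{thm}

\begin{proof}
This is \cite[Theorem~7.5.2]{Moc}, in the form given in \cite[Section~2.1]{GK4}, with the residues taken one at a time. The substitution $\lambda=rt_1/(r-1)$ accounts for the factor $r$ that appears there. The inequalities imposed there hold after the twist. A universal sheaf need not exist globally, see \cite[Section~4]{GK2}.
\end{proof}

\subsection{A family of linear forms}
Let $x=b+\gamma(w+w^{-1})$. We identify a function $f$ of $x$ with the sequence of coefficients in $f=f_0+\sum_{k\ge1}f_k(w^k+w^{-k})$, and set
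\[
f_+(w)=\sum_{k\ge1}f_kw^k,\qquad(f,h)=\sum_{k\ge1}kf_kh_k,\qquad\nu(f)=\sum_{k\ge1}f_{2k}.
\]
Let $\ell_u$ be the sequence with $(\ell_u)_0=-\log(-u)$ and $(\ell_u)_k=-u^k/k$. For $|u|<1$ it is the function $\log(w+w^{-1}-u-u^{-1})$. For all $u$ and $v$ we use the rules
\[
(f,\ell_u)=-f_+(u),\qquad(\ell_u,\ell_v)=-\log(1-uv),\qquad2\nu(\ell_u)=\log(1-u^2).
\]
For polynomials $f$, and modulo $2\pi i$ for $f=\ell_v$, they give
\begin{equation}\label{eq:refl}
f_0-(f,\ell_u+\ell_{1/u})=f|_{w=u}.
\end{equation}
For a sequence with values in $H^2(S)$ we put, using the intersection form,
\[
G_c(f)=\exp\bigl(cf_0-\tfrac12(f,f)+K\nu(f)\bigr).
\]

Fix $r$ and a nilpotent potential $V=(U,A,B)$. Define
\begin{gather*}
Y(w)=\gamma^rw^re^{U_+(1/w)},\qquad\Lambda=\gamma e^{-U_0/2r},\qquad Q=\Lambda^{2r},\\
\rho(h)=\oint h\,d\log Y=rh_0-(U,h),\qquad D_\pm=r-\sum_k(\pm1)^kkU_k .
\end{gather*}
Then $Y(w)Y(1/w)=Qe^U$. Weierstrass preparation gives a nilpotent polynomial $M(x)$, and points $w_j$ congruent to $e^{\pi ij/r}$ modulo nilpotents, with
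\begin{equation}\label{eq:factor}
Y(w)-Y(1/w)=\gamma^r(w-w^{-1})e^{M}\prod_{j=1}^{r-1}(w+w^{-1}-w_j-w_j^{-1}).
\end{equation}
In terms of $\xi=\frac12\log(Y(w)/Y(1/w))$ and $M^\circ=M-\frac12(U-U_0)$ this reads
\begin{equation}\label{eq:sinh}
2\sinh\xi=(w-w^{-1})e^{M^\circ}\prod_j(w+w^{-1}-w_j-w_j^{-1}).
\end{equation}
Differentiating \eqref{eq:factor} at $w=\pm1$, we find
\begin{equation}\label{eq:D}
\sD:=\frac{\exp\bigl(\frac12(U,U)+\nu(U)-M_0-2\nu(M)\bigr)}{\prod_j(w_j^{-1}-w_j)}=i^{r-1}\Bigl(\frac{e^{(U,U)}}{D_+D_-}\Bigr)^{1/2}.
\end{equation}
For $\ba=(a_1,\dots,a_{r-1})$ let
\[
\SW(\ba)=\prod_j\SW(a_j),\qquad\|\ba\|=\sum_jja_j,\qquad\ell_\ba=\sum_j\bigl(a_j\ell_{1/w_j}+(K-a_j)\ell_{w_j}\bigr).
\]

\begin{defn}
Let $\varepsilon_\alpha=i^{\,d-(r-1)(cK+\chi)}$, where $d=\chi-\chi(\alpha,\alpha)$. We define
\begin{gather*}
\Phi_\alpha(V)=\varepsilon_\alpha\gamma^{-d}e^{\rho(B)-\chi(\alpha)U_0}\,\sD^\chi\sum_\ba\SW(\ba)\,G_c(A+KM+\ell_\ba),\\
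J_\alpha(V)=\frac r2\oint\Phi_\alpha(V)\,d\log Q .
\end{gather*}
The integral is taken over a small circle in $\gamma$, with $b$ determined by $\rho(x)=0$.
\end{defn}

The undefined pairing $(\ell_{w_j},\ell_{1/w_j})$ has coefficient $a_j(K-a_j)=0$ and is omitted. All other logarithms in $G_c$ have integer coefficients.

Adding constants to $U,A,B$, or a multiple of $x$ to $B$, shows that $J_\alpha$ replaces the descendents of degree zero by their values on $\alpha$, and $\lambda(F)$ by $0$. Rescaling $x$, $b$ and $\gamma$ shows that $J_\alpha$ vanishes in degrees other than $d$. So $J_\alpha(V)$ makes sense for germs of holomorphic potentials. It is then given by the same formula, because $U_k=O(\gamma^k)$ and \eqref{eq:factor} persists for small $\gamma$.

\begin{lem}\label{lem:var}
We have $d\log Q\wedge d\rho(x)=2D_+D_-\,d\log\gamma\wedge db$. If $U$ and $Q$ vary subject to $\rho(x)=0$, and $\delta(U+\log Q)=W'$, then at fixed $x$
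\[
\delta\log Y\,dx=dW_+(1/w),\qquad\delta\rho(h)=(W,h').
\]
\end{lem}

\begin{proof}
The sums of $kU_k$ over odd and over even $k$ are $\gamma(U')_0$ and $\gamma(U')_1$. Call them $s_1$ and $s_2$. The Jacobian matrix in question has rows $(2r-2s_2,\,-s_1/\gamma)$ and $(-2\gamma s_1,\,r-s_2)$, which gives the first claim.

The form $\delta\log Y\,dx$ is a Laurent polynomial in $w$ times $dw$. It is regular at infinity because $\log Y=r\log x+O(x^{-2})$. Its sum with its image under $w\mapsto1/w$ is $dW$. These properties determine it, and the last formula follows by partial integration.
\end{proof}

Let $\gamma$ and $b$ be expressed through $\Lambda$, subject to $\rho(x)=0$, and put
\begin{equation}\label{eq:Z}
Z_\ba(V)=(\gamma/\Lambda)^{(r^2-1)\chi}\bigl(e^{(U,U)}D_+D_-\bigr)^{-\chi/2}e^{\rho(V^4)}\,G_0(A+KM+\ell_\ba).
\end{equation}

\begin{lem}\label{lem:norm}
With $\bar V(x)=V(x+c/r)$ we have
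\[
J_\alpha(V)=r^2i^d\Coeff_{\Lambda^d}\sum_\ba\zeta^{\|\ba\|c}\SW(\ba)Z_\ba(\bar V).
\]
\end{lem}

\begin{proof}
Choose $\log(-w_j^{\pm1})=\pm(\log w_j-\pi i)$. The equation $\xi(w_j)=\pi ij$ gives $\rho(\ell_{1/w_j}-\ell_{w_j})=2\pi i(j-r)$. On a circle $|w|>1$ we have $\oint\log(1-e^{-2\xi})\,d\xi=0$. By \eqref{eq:sinh} this says
\[
\rho\Bigl(M^\circ+\tfrac12\sum_j(\ell_{w_j}+\ell_{1/w_j})\Bigr)+\nu(U)=0 .
\]
Hence $f=A+KM+\ell_\ba$ satisfies
\[
\rho(f-A)+K\nu(U)+\tfrac12K(U,U)=\pi i\sum_j(2a_j-K)(j-r).
\]
We have $\bar U=U$, $\bar A=A-cU/r$ and $\bar V^4=V^4+c(A+\frac12KU)/r-c^2U/2r^2$. Therefore
\[
e^{\rho(B)}G_c(f)=i^{(r-1)cK}\zeta^{\|\ba\|c}\,e^{\chi\rho(U)+(c^2/2r-cK/2)U_0}\,e^{\rho(\bar V^4)}G_0(f-cU/r).
\]
Insert this and \eqref{eq:D} into $\Phi_\alpha$, and use $\rho(U)=rU_0-(U,U)$. The coefficient of $U_0$ in the exponent becomes $(d+(r^2-1)\chi)/2r$. So $\Phi_\alpha(V)$ is $(i/\Lambda)^d$ times the sum in the statement.
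\end{proof}

\begin{lem}\label{lem:reg}
Let $f$ be a nilpotent polynomial with values in $H^2(S)$, and regard the $w_j$ as indeterminates. Then
\[
\prod_j(w_j^{-1}-w_j)^{2-\chi}\sum_\ba\SW(\ba)\,G_c(f+\ell_\ba)
\]
is a symmetric polynomial in the $w_j+w_j^{-1}$.
\end{lem}

\begin{proof}
Let $K_0$ be the canonical class of the minimal model, and let $h_a(u)=(-u)^{-ca}e^{af_+(u)}$. The expression is the product of $G_c(f)$, one factor for each exceptional class $E$, and one factor for the minimal model. We include $\prod_j(w_j^{-1}-w_j)^{2-\chi}$ in the last factor.

Each factor is invariant under permutations and inversions of the $w_j$. It can have poles only along $w_i=w_j^{\pm1}$ and $w_j=\pm1$. These divisors are fixed by reflections, so simple poles cannot occur. It therefore suffices to show that all poles are at most simple.

For $C=E$, and for $C=K_0$ if $S$ is of general type, the sum has the form
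\[
\sum_{u_j=w_j^{\pm1}}\pm\prod_jh_C(u_j)\prod_{i\le j}(1-u_iu_j)^{C^2}.
\]
We have $E^2=-1$. We also have $K_0^2\ge\max(1,2\chi-6)\ge\chi-3$ by Noether's inequality. So the poles are at most simple in these cases. In the other cases of \eqref{eq:SW} the sum is $\prod_j\sum_a\SW(a)h_a(1/w_j)h_{K_0-a}(w_j)$, which vanishes to order at least $\chi-2$ at $w_j=\pm1$.
\end{proof}

\subsection{Hilbert schemes of points}

\begin{prop}\label{prop:one}
For $r=1$ we have $Z(V):=\sum_n(-Q)^n\int_{S^{[n]}}e^{[V,\cI_n]}=Z_\emptyset(V)$. Hence $I_\alpha=J_\alpha$ in rank one.
\end{prop}

\begin{proof}
Let $\EE$ be the normalised expectation defined by $Z$. It sends classes on the spaces $S^{[n]}\times S$ to classes on $S$. Put $\mathbf Y(x)=\exp\tr\log(x-\cdot)(\cI_n)$, a Laurent series in $x^{-1}$.

The nested Hilbert scheme $S^{[n,n+1]}$ is the projectivisation of $\cI_n$ over $S^{[n]}\times S$, and of $\mathcal Ext^1(\cI_{n+1},K)$ over $S^{[n+1]}\times S$ (see \cite[Section~6]{MaN}). Let $l$ be the first Chern class of its tautological line bundle $\cI_n/\cI_{n+1}$. By the projective bundle formula, the two push-forwards of $(x-l)^{-1}$ are $1/\mathbf Y(x)$ and the polar part of $\mathbf Y(x+K)$. Moreover
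\[
[V,\cI_n]-[V,\cI_{n+1}]=\hat V(l+K/2),\qquad\hat V=V''+\tfrac1{24}(K^2-2e_S)V''''.
\]
It follows that
\begin{equation}\label{eq:loop}
\EE\bigl(\mathbf Y(x+K/2)+Qe^{-\hat V(x)}/\mathbf Y(x-K/2)\bigr)\quad\text{is a polynomial in }x .
\end{equation}
We examine this in each degree on $S$. Put $\sigma=\gamma(w-w^{-1})$ and $L=\log\sinh\xi$. By \eqref{eq:sinh}, $\sigma/\sinh\xi$ and $R=\sigma\coth\xi$ are polynomials in $x$.

\emph{Degree zero.} The coefficients of the degree zero part $\mathbf Y^0$ are inserted by differentiating with respect to $V^4$. So $\EE$ vanishes on the ideal generated by the polar coefficients of $\mathbf Y^0+Qe^U/\mathbf Y^0$. These equations determine $\mathbf Y^0=x+O(x^{-1})$ order by order in $Q$, and $Y$ solves them. Thus $Z$ depends on $V^4$ through the factor $e^{\rho(V^4)}$.

\emph{Degree two.} Write $\EE\log\mathbf Y=\log Y+\eta_1+\eta_2$, where $\eta_k=O(x^{-2})$ has degree $2k$ on $S$. Put $j=\eta_1+\frac12(V^2)''$. Then \eqref{eq:loop} says that $\sigma(j+\frac12KL')$ is a polynomial. With $f=A+KM$, the unique solution is
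\[
\eta_1\,dx=-d\bigl(f_+(1/w)+\tfrac12K\log(1-w^{-2})\bigr).
\]
For $h\in H^2(S)[x]$ we obtain $\EE[h,\cI_n]=-\oint h'\eta_1\,dx=-(h',f)+K\nu(h')$. Thus $Z$ depends on $V^2$ through the factor $G_0(f)$.

\emph{Degree four.} The quotient $Z/Z_\emptyset$ now depends only on $U$ and $\Lambda$, and it is $1$ at $\Lambda=0$. It remains to show that it is killed by $\delta=\Lambda\partial_\Lambda$. We may check this at a point where $A=-KM$ and $B=0$. There $j=\frac12K(\sigma^{-1}-L')$.

By the previous steps and Lemma~\ref{lem:var}, the variance of $\tr h(\cI_n)$ is $-e_S(h',h')$, and the higher cumulants vanish. For $h=\log(x-\cdot)$ we have $(h',h')=\gamma^2\sigma^{-4}$. So \eqref{eq:loop} says that
\[
\exp\bigl(\tfrac12K\xi'+\tfrac12Kj'-\tfrac12e_S\gamma^2\sigma^{-4}\bigr)\cosh\bigl(\xi+j+\eta_2+\tfrac18K^2\xi''\bigr)
\]
is a polynomial. Multiply its degree four part by $\sigma/\sinh\xi$ and take the coefficient of $x^{-1}$. Since $\eta_2=\EE(n)x^{-2}+\cdots$, we get
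\begin{multline}\label{eq:four}
-\tfrac12\delta\log Z=\oint\Bigl(-\tfrac12e_S\gamma^2R\sigma^{-4}+R\bigl(\tfrac18K^2\xi'^2+\tfrac12Kj'+\tfrac12j^2\bigr)\\
+\sigma\bigl(\tfrac12K\xi'j+\tfrac18K^2\xi''\bigr)\Bigr)dx .
\end{multline}

Let $x_\pm=b\pm2\gamma$, $R_\pm=R(x_\pm)=\pm2\gamma/D_\pm$ and $R'_\pm=R'(x_\pm)$. Put $R^*=R'_++R'_-$ and $g=\delta\log\gamma$. Lemma~\ref{lem:var} with $W=2x$ gives
\[
\delta\xi=-\sigma',\qquad\delta L=-R\sigma'/\sigma,\qquad\delta\rho(U)=2-D_+-D_- .
\]
Comparing with \eqref{eq:sinh}, we find $\delta x_\pm=R_\pm$ and
\[
\delta M^\circ=g+m,\qquad m=-\frac12\sum_\pm\frac{R-R_\pm}{x-x_\pm},\qquad m(x_\pm)=-\tfrac12(R'_\pm+g).
\]
From $R^2=\sigma^2+4\gamma^2e^{-2M^\circ}$ we get $R_\pm(M^\circ)'(x_\pm)=D_\pm-R'_\pm$. As $D_\pm=e^{M^\circ(x_\pm)}$, it follows that $\delta\log D_\pm=\frac12g+D_\pm-\frac32R'_\pm$. Hence
\begin{align}
\delta\log Z_\emptyset&=-\tfrac12\chi\,\delta\bigl(\rho(U)+U_0+\log D_+D_-\bigr)+K^2\nu(m)\notag\\
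&=\tfrac34\chi(R^*-2g)-K^2\bigl(\tfrac18(R^*+2g)+\tfrac12m_0\bigr).\label{eq:target}
\end{align}

In \eqref{eq:four} the first term contributes $-\frac1{32}e_S(R^*-2g)$. The rest is a multiple of $K^2$. Its part that is odd in $\sigma$ is $\frac14\sigma(\sigma^{-1}\coth\xi)'$, with integral $\frac14\oint\sigma^{-1}\delta L\,dx=\frac14m_0$. Its even part is the rational function
\[
\tfrac18R\sigma^{-2}+R\bigl(\tfrac18L'^2-\tfrac14L''\bigr)+\tfrac18\bigl(\sigma\xi''-R\xi'^2\bigr).
\]
The residues of these three terms at $x_\pm$ are
\[
\pm\frac{R_\pm}{32\gamma},\qquad\frac5{32}R'_\pm+\frac{D_\pm-R'_\pm}8\pm\frac{R_\pm}{64\gamma},\qquad-\frac{D_\pm}8 .
\]
Since $R_+-R_-=4\gamma g$, they add up to $\frac1{32}(R^*+6g)$. With $e_S=12\chi-K^2$, this shows that $\delta\log Z$ equals \eqref{eq:target}. The last claim follows from Lemma~\ref{lem:norm}.
\end{proof}

\subsection{Sheaves of higher rank}

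\begin{prop}\label{prop:rec}
For $r\ge2$ and every descendent polynomial $P$,
\[
\Res_\lambda J_\alpha\Bigl(\frac{P(Fe^\lambda)}{\eu\pi_!(Fe^\lambda)}\Bigr)=\mathcal R_\alpha(P;J).
\]
\end{prop}

\begin{proof}
Let $P=e^{[V,F]}$ with $V=(U,A,B)$ nilpotent. We write both sides as integrals of the same holomorphic two-form on $(\C^*)^2$.

\emph{The left-hand side.} By \eqref{eq:GRR}, $J_\alpha$ is applied to the translate by $\lambda$ of $\tilde V=(U+\log x,A,B)$. We mark the data of $\tilde V$ by a tilde. Translation replaces the condition $\tilde\rho(x)=0$ by $\tilde\rho(x)=r\lambda$. So the left-hand side is the integral of
\[
\omega=\tfrac12\Phi_\alpha(\tilde V)\,d\log\tilde Q\wedge d\tilde\rho(x)
\]
over a torus on which $|b|=1$ and $|\gamma|$ is small.

Put $b=-\gamma(s+s^{-1})$. The torus has two lifts to the plane of $(\gamma,s)$, one with $s$ small and one with $s$ large. Their classes in $H_2((\C^*)^2)$ are opposite. On the first, $\log x=\log\gamma+\ell_s$ and
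\[
\tilde Y=\gamma^rw^{r-1}(w-s)e^{U_+(1/w)}.
\]
Modulo nilpotents, the left-hand side of \eqref{eq:factor} divided by $\gamma^r(w-w^{-1})$ is monic of degree $r-1$ in $w+w^{-1}$, for every $s$. So $\tilde M$ is a nilpotent polynomial. Its coefficients and the symmetric functions of the $w_j+w_j^{-1}$ are Laurent polynomials in $\gamma$ and $s$.

By Lemma~\ref{lem:var} and \eqref{eq:D}, the form $d\log\tilde Q\wedge d\tilde\rho(x)$ is $\tilde\sD^{-2}$ times a regular form. Indeed, the pole of $e^{(\tilde U,\tilde U)}$ at $s^2=1$ cancels against $db/ds$. By Lemma~\ref{lem:reg}, $\omega$ is therefore regular on $(\C^*)^2$. It remains to identify it on the second lift.

\emph{Reduction to curves.} If $C\in|a|$ is a smooth connected curve, then $\eu(\cO(a)^{[n]})$ is the class of $C^{[n]}$. On $C^{[n]}\times S$ we have $\cI_n(a)=\cO+G$, where $G=\cO_C(a-\mathcal Z)$ and $\mathcal Z$ is the universal divisor. Let $-u$ be the class of $C^{[n-1]}\subset C^{[n]}$, and $\vartheta$ that of the theta divisor. By \cite[Chapter~VIII]{ACGH} and $H^3(S)=0$,
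\begin{gather*}
\ch G=e^u\bigl(a+(\tfrac12a^2-n-\vartheta)\pt\bigr),\\
\int_{C^{[n]}}h(u)e^{k(u)\vartheta}=(-1)^n\oint h(u)\bigl(1-uk(u)\bigr)^{1+(a^2+aK)/2}\frac{du}{u^{n+1}}.
\end{gather*}
The resulting formula for descendent integrals against $\eu(\cO(a)^{[n]})$ is polynomial in $a$ on both sides. It holds for very ample $a$, hence for all divisor classes. From now on $a^2=aK$.

\emph{The right-hand side.} We mark the data of rank $r-1$ by a check. By Serre duality and \eqref{eq:GRR}, the integrand of $\mathcal R_\alpha$ is the product of the sign $(-1)^{\chi(\check\alpha,\cI_n(a))}$, the factor
\[
\exp\bigl(B(0)-\chi U(0)+aA(u)+nU(u)+\vartheta U'(u)\bigr),
\]
and $e^{[\check V,Fe^\lambda]}$, where
\begin{gather*}
\check U=U-\log x,\qquad\check A=A+K\log x-2a\log(x-u),\\
\check B=B+(a^2-2n)\log(x-u)+2\vartheta/(x-u).
\end{gather*}
Riemann--Roch gives
\begin{equation}\label{eq:dd}
\begin{gathered}
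d-\check d=\chi-2\chi(\alpha)+(2a-K)\check c-\check ra^2+2\check rn,\\
(-1)^{\chi(\check\alpha,\cI_n(a))}\varepsilon_{\check\alpha}=(-1)^{\chi+\check ra^2+n}\varepsilon_\alpha .
\end{gathered}
\end{equation}

As before, $\Res_\lambda J_{\check\alpha}$ is the integral of $\frac12\Phi_{\check\alpha}(\check V)\,d\log\check Q\wedge d\check\rho(x)$. We use the lift with $s$ large, where $\log x=\log\gamma+\ell_{1/s}$. Then
\begin{equation}\label{eq:cmp}
\begin{gathered}
\tilde Y=x\check Y,\qquad\tilde\rho(h)=h(0)+\check\rho(h)\quad\text{for polynomials }h,\\
e^{-\tilde U_0}=-s\gamma^{-1}e^{-U_0},\qquad e^{-\check U_0}=-s\gamma e^{-U_0}.
\end{gathered}
\end{equation}
In particular $\check Q=\tilde Q$ and $\check\rho(x)=\tilde\rho(x)$.

Regard $\check Y$ as a function of $x$ on $|w|>1$. Then $e^{\check\rho(\log(x-u))}=(-1)^{\check r}\check Y(u)$. Put $\varphi(u)=\check Qe^{U(u)}/\check Y(u)^2$. The terms depending on $n$ and $\vartheta$ combine to $(-\varphi)^ne^{\vartheta\varphi'/\varphi}$. On the circle $|u|=\frac12$ the sum over $n$ is a convergent geometric series, and
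\[
\oint h(u)\Bigl(1-\frac{u\varphi'}\varphi\Bigr)^{1+a^2}\frac{du}{u-\varphi}=h(u)\bigl(1-\varphi'(u)\bigr)^{a^2}.
\]
On the right, and from now on, $u$ is the small root of $u=\varphi(u)$. Thus $-\mathcal R_\alpha(P;J)$ is the integral of $\frac12\Psi\,d\log\tilde Q\wedge d\tilde\rho(x)$, where
\begin{multline*}
\Psi=\varepsilon_\alpha(-1)^\chi e^{\tilde\rho(B)-\chi U(0)-(\chi(\alpha)-\chi)\check U_0}\,\check\sD^\chi\\
\times\sum_{\check\ba,a}\SW(\check\ba)\SW(a)\,\gamma^{-\check d}e^{aA(u)}\bigl(\check Y(u)(1-\varphi'(u))\bigr)^{a^2}G_{\check c}(\check f).
\end{multline*}
Here $\check f=\check A+K\check M+\ell_{\check\ba}$, and $\check d$ is taken at $n=0$.

\emph{Comparison.} We have
\begin{equation}\label{eq:node}
\tilde Y(w)-\tilde Y(1/w)=\check Y(x)\,(x-\varphi(x)).
\end{equation}
So the points $w_j$ of $\tilde V$ are those of $\check V$ together with the small solution $v$ of $x(v)=u$. Also $\check M=\tilde M+\ell_v-\ell_{1/s}$. With \eqref{eq:refl} at $w=s$ this gives
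\begin{equation}\label{eq:DD}
\tilde\sD=s^{-1}e^{U_0-U(0)}\,\check\sD .
\end{equation}
Put $f=A+K\tilde M+\ell_{\check\ba}$. The term $(\check\ba,a)$ of $\Phi_\alpha(\tilde V)$ involves $\tilde f=f+a\ell_{1/v}+(K-a)\ell_v$, whereas $\check f=f+(K-2a)(\ell_v+\log\gamma)$. By \eqref{eq:refl},
\[
\frac{G_c(\tilde f)}{G_{\check c}(\check f)}=\gamma^{(2a-K)\check c}e^{aA(u)}\Bigl((v^{-1}-v)e^{\tilde M(u)}\prod_{j\le r-2}(v+v^{-1}-w_j-w_j^{-1})\Bigr)^{a^2}.
\]
Differentiating \eqref{eq:factor} and \eqref{eq:node} at $w=1/v$ shows that the bracket equals $\gamma^{-\check r}\check Y(u)(1-\varphi'(u))$. Together with \eqref{eq:dd}, \eqref{eq:cmp} and \eqref{eq:DD}, this gives $\Psi=\Phi_\alpha(\tilde V)$ term by term. As the two lifts have opposite classes, the proposition follows.
\end{proof}

Apply Proposition~\ref{prop:rec} to $P^\sharp$. Its left-hand side becomes $J_\alpha(P)$, so $I_\alpha=J_\alpha$ by induction on $r$. Let $\bar\cE=\cE\otimes(\det\cE)^{-1/r}$. Theorem~\ref{thm:moc} and Lemma~\ref{lem:norm} now give
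\begin{equation}\label{eq:desc}
\int_{[\cM]^{\vir}}e^{[V,\bar\cE]}=r^2i^d\Coeff_{\Lambda^d}\sum_\ba\zeta^{\|\ba\|c}\SW(\ba)Z_\ba(V).
\end{equation}
Neither side changes under the twist required in Theorem~\ref{thm:moc}.

\section{Complex genera of moduli spaces of sheaves}

Let $f_\phi$ be holomorphic near $0$ with $\psi:=f_\phi(0)\ne0$. The associated genus is $\phi(\cM)=\int_{[\cM]^{\vir}}f_\phi(T^{\vir})$, where $T^{\vir}=\pi_!(\cO-\cE^\vee\otimes\cE)$. Put
\[
g=\log(f_\phi/\psi),\qquad\sk(x)=g(x)+g(-x),\qquad g_{\rm odd}(x)=\tfrac12(g(x)-g(-x)).
\]
For a linear form $\tau$ write $(h*\tau)(x)=\tau(h(x-\cdot))$.

Consider the data $U,\gamma,\rho,Y$ \emph{of rank one} determined by
\begin{equation}\label{eq:fix}
\Lambda=i\psi p^{1/2},\qquad\rho(x)=0,\qquad U=\sk*\rho .
\end{equation}
At $p=0$ the form $\rho$ is evaluation at $0$. So for small $p$ the implicit function theorem gives a unique solution, with $U$ holomorphic on a fixed disc. By uniqueness $U$ is even, $b=0$ and $D_+=D_-=:D$. Put
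\[
\mu=-g_{\rm odd}*\rho,\qquad(\cK h)(x)=(\sk(x-\cdot),h),\qquad\langle f,h\rangle=(f,(1+\cK)^{-1}h).
\]

The function $t=e^\xi$ is a coordinate near $|w|=1$, and $x$ is an odd function of $t+t^{-1}$. A superscript $t$ will indicate that a construction of Section~2.2 is made with $t$ in place of $w$. Put
\[
\sX=\frac1\Lambda\frac{dx}{d(t+t^{-1})}\Big|_{t=1}=\frac\gamma{\Lambda D^2},\qquad\{f,h\}=\langle f,h\rangle-(f,h)^t .
\]
We have $(f,h)=\oint\oint_{|w|>|w'|}f(w)h(w')\,d_wd_{w'}\log(w-w')$, and likewise for $t$. So $\{\ ,\ \}$ has a kernel that is holomorphic near $|t|=|t'|=1$, and it extends to bounded sequences. With $t_j=e^{\pi ij/r}$ and $\kappa_j=2a_j-K$ we define
\begin{gather*}
\cL=\frac12\sum_{u^{2r}=1}\ell^t_u,\qquad\cL_j=\ell^t_{1/t_j}-\ell^t_{t_j},\qquad N_\ba=K\cL+\frac12\sum_j\kappa_j\cL_j,\\
\beta_\ba=(2^{r-1}r^{r+1})^{K^2/4}\prod_{i<j}\Bigl|\frac{1-t_it_j}{t_i-t_j}\Bigr|^{\kappa_i\kappa_j/2}.
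\end{gather*}

\begin{prop}\label{prop:genus}
Let $\sH^2=\sum_n\phi(\mathrm{K3}^{[n]})p^n$. Then $\phi(\cM)$ is the coefficient of $p^{d/2}$ in
\begin{multline*}
r^{2-\chi}\,\sH^\chi\,(\sH\sX)^{-K^2/12}\sum_\ba\zeta^{\|\ba\|c}\SW(\ba)\,\beta_\ba\\
\times\exp\bigl(-\tfrac12\{N_\ba,N_\ba\}+rK\langle\mu,N_\ba\rangle-\tfrac12r^2K^2\langle\mu,\mu\rangle\bigr).
\end{multline*}
For $r=1$ this series equals $\sum_n\phi(S^{[n]})p^n$.
\end{prop}

\begin{proof}
Write the K\"unneth decomposition as $\tr h(\bar\cE)=\tau_0(h)+\tau_2(h')+\tau_4(h'')\pt$. Grothendieck--Riemann--Roch gives
\[
\tr g(T^{\vir})=-\tau_4(\sk*\tau_0)+\tfrac12\tau_2(\sk*\tau_2)+K\tau_2(g_{\rm odd}*\tau_0)-\tfrac12\chi\,\tau_0(\sk*\tau_0).
\]
In \eqref{eq:desc} the classes $\tau_0$, $\tau_2$, $-\tau_4$ are inserted by differentiating with respect to $V^4$, $(V^2)'$, $U$. We apply the exponential of the resulting operator to $Z_\ba$ and set $V=0$. For this we may take $g$ to be a polynomial with formal coefficients. Until we evaluate at a fixed point, $U$ is variable and all data are of rank $r$.

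First, $\tau_0$ acts on $Z_\ba$ as $\rho$. Next, the factor $G_0$ in \eqref{eq:Z} is $\exp(-\frac12(N,N))$ for
\[
N=(V^2)'+KM^\circ+\ell_\ba+\tfrac12K(\ell_1+\ell_{-1}),
\]
where the pairing of the last summand with itself is omitted. The third term of the operator shifts $(V^2)'$ by $Kg_{\rm odd}*\rho$. The second term is a heat operator acting on a Gaussian. It produces the factor $\det(1+\cK)^{-b_2(S)/2}$ and replaces $(N,N)$ by $(N,(1+\cK)^{-1}N)$.

The first term is evaluated by the Lagrange--Good formula~\cite{Good},
\[
\sum_{\mathbf n}\frac1{\mathbf n!}\partial_U^{\mathbf n}\bigl(T(U)^{\mathbf n}h(U)\bigr)\Big|_{U=0}=\frac{h(U^*)}{\det(1-T'(U^*))},\qquad U^*=T(U^*),
\]
with $T(U)=\sk*\rho$. By Lemma~\ref{lem:var}, $\det(1-T')=\det(1+\cK)$. The fixed point is $r$ times the solution of \eqref{eq:fix}, with the same $\gamma$. So $\rho$, $\xi$ and $D_\pm$ are $r$ times their values in rank one. Also $(U^*,U^*)+\rho(U^*)=2r^2\log(\gamma/\Lambda)$.

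In terms of the rank one data, $Z_\ba$ has therefore become
\begin{equation}\label{eq:gauss}
\det(1+\cK)^{-e_S/2}\Bigl(\frac\Lambda{r\gamma D}\Bigr)^\chi\exp\bigl(-\tfrac12\langle N,N\rangle\bigr).
\end{equation}
Here $(V^2)'=-rK\mu$, and the same divergent term is omitted.

We now pass to the coordinate $t$. The points $\pm1$ and $w_j^{\pm1}$ are the solutions of $t^{2r}=1$. Let $N_\epsilon$ be the function obtained from $N_\ba$ by replacing each $\ell^t_u$ with $\ell^t_{(1-\epsilon)u}$. In the coordinate $w$ it is the corresponding combination of sequences $\ell$, plus a holomorphic function. By \eqref{eq:sinh}, this function tends to $KM^\circ$ as $\epsilon\to0$, up to a constant. The omitted pairing contributes a factor asymptotic to $(4\epsilon/D)^{K^2/4}$. So the exponential in \eqref{eq:gauss} is the limit, coefficientwise in $p^{1/2}$, of
\[
(D/4\epsilon)^{K^2/4}\exp\bigl(-\tfrac12\langle N_\epsilon-rK\mu,\,N_\epsilon-rK\mu\rangle\bigr).
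\]
With this regularisation, and up to terms tending to zero,
\begin{gather*}
(\cL,\cL)^t=-\tfrac r2\log4r\epsilon,\qquad(\cL,\cL_j)^t=0,\\
(\cL_j,\cL_j)^t=-2\log\frac{\sin(\pi j/r)}\epsilon,\qquad(\cL_i,\cL_j)^t=-2\log\Bigl|\frac{1-t_it_j}{t_i-t_j}\Bigr|\quad(i\neq j).
\end{gather*}
We have $\kappa_j^2=K^2$ and $\prod_j2\sin(\pi j/r)=r$. Hence $(4\epsilon)^{-K^2/4}\exp(-\frac12(N_\epsilon,N_\epsilon)^t)$ tends to $\beta_\ba$.

This gives the stated series with $\sH=\det(1+\cK)^{-6}\Lambda/(\gamma D)$. The factor $(i\psi)^d$ is absorbed by \eqref{eq:fix}. For $r=1$, Proposition~\ref{prop:one} gives an identity of series, and taking $S$ to be a K3 surface identifies $\sH$.
\end{proof}

\section{Elliptic genera of moduli spaces of sheaves}

Let $0<|q|<1$, $y=e^z$, and
\[
\theta(x)=(e^{x/2}-e^{-x/2})\prod_{n\ge1}\frac{(1-q^ne^x)(1-q^ne^{-x})}{(1-q^n)^2}.
\]
The elliptic genus belongs to $f_\phi(x)=x\,\theta(x-z)/\theta(x)$. Thus $\psi=\theta(-z)$ is the weak Jacobi form of weight $-1$ used in~\cite{NW}. With $\phi_{0,1}=\frac12\Ell(\mathrm{K3})$, expanding $f_\phi$ gives
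\[
\Ell(S)=\chi\,\phi_{0,1}+K^2\phi_K,\qquad\phi_K=\tfrac12(\partial_z\psi)^2-\tfrac18\phi_{0,1}.
\]

\begin{thm}[Borisov--Libgober]\label{thm:BL}
For $h=\sum h(m,l)q^my^l$ let
\[
\mathsf L(h)=\prod_{n\ge1}\prod_{m,l}(1-p^nq^my^l)^{-h(nm,l)}.
\]
Then $\sum_n\Ell(S^{[n]})p^n=\sH^\chi\sB_1^{K^2}$, where $\sH=\mathsf L(\phi_{0,1})$ and $\sB_1=\mathsf L(\phi_K)$.
\end{thm}

\begin{proof}
This is the formula of~\cite{DMVV}, proved in~\cite{BL}.
\end{proof}

\subsection{A curve of genus two}

\begin{defn}\label{def:curve}
Let
\[
\Theta(x,v)=\sum_{n\in\Z}(-1)^np^{n^2/2}v^n\,\theta(x-nz).
\]
Let $x(t)$ and $m(t)$ be the power series in $p^{1/2}$, with coefficients polynomial in $t+t^{-1}$ and with constant terms $0$ and $i$, such that
\[
\Theta(x,mt)=\Theta(x,m/t)=0 .
\]
Put $v(t)=t\,m(t)$ and $\Omega(t,t')=\Theta\bigl(x(t)-x(t'),v(t)/v(t')\bigr)/(t-t')$. We define two series with constant term $1$:
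\[
\sE(t,t')=\Bigl(\frac{\Omega(t,t')^2}{\Omega(t,t)\,\Omega(t',t')}\Bigr)^{1/2},\qquad\sX=\frac1{i\psi p^{1/2}}\frac{dx}{d(t+t^{-1})}\Big|_{t=1}.
\]
\end{defn}

To see that $x$ and $m$ exist and are unique, take the sum of the two equations, and their difference divided by $p^{1/2}(t-t^{-1})$. At $p=0$ these have the simple solution $(0,i)$. The series $\Omega$ is $p^{1/2}(t+i)(t'+i)$ times a unit, so $\sE$ is well defined.

Up to a constant, $\Theta$ is an odd Riemann theta function of genus two. In the coordinates $(x,-\log v)$ its lattice is spanned by $(2\pi i\Z)^2$, $(\log q,z)$ and $(z,\log p)$. In the proofs we take $z\neq0$ small and then $p$ small. This suffices, since all coefficients are meromorphic in $z$.

\begin{lem}\label{lem:curve}
The function $x(t)$ of Section~3 is that of Definition~\ref{def:curve}, and $m=ie^\mu$. The map $t\mapsto(x(t),v(t))$ parametrises an annulus in the genus two curve $\Sigma=\{\Theta=0\}$.
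\end{lem}

\begin{proof}
Put $\cY=\exp(\log\theta*\rho)$. This function is odd and has the quasi-periodicity of $\theta$. It is holomorphic and non-zero away from the translates of the slit $[-2\gamma,2\gamma]$. Near the slit it is $Y(w)$ times a holomorphic unit in $x$. Since $Y(w)Y(1/w)=\Lambda^2e^U$, equation \eqref{eq:fix} becomes
\[
\cY|_w\,\cY|_{1/w}=p\,\cY(x-z)\,\cY(x+z).
\]
Put $v=p^{-1/2}\cY(x)/\cY(x-z)$. Near the slit, $v|_w/v|_{1/w}=t^2$ and
\[
v|_w\,v|_{1/w}=\cY(x+z)/\cY(x-z)=-e^{2\mu}.
\]
So $v=ie^\mu t$.

Cut the torus $\C/(2\pi i\Z+\Z\log q)$ along the slit and along its translate by $z$. Glue the two cuts, identifying the point $w$, $|w|<1$, with the point $x(w)+z$. This gives a curve $\Sigma$ of genus two. By the first displayed equation, $(x,v)$ continues across the cut with the identification $(x,v)\sim(x+z,v/p)$. Also $v(x+\log q)=e^{-z}v(x)$.

Hence $dx$ and $-d\log v$ are the normalised holomorphic differentials of $\Sigma$, and its period lattice is that of $\Theta$. So $\Theta(x,v)$ has exactly two zeros on $\Sigma$ unless it vanishes identically. As $\cY$ is odd, $\Sigma$ contains the points $(0,1)$, $(0,-1)$ and $(z/2,-p^{-1/2})$. The series $\Theta$ vanishes at all three, by the symmetries $n\mapsto-n$ and $n\mapsto1-n$. So it vanishes on $\Sigma$.
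\end{proof}

It follows that $(t-t')\sE(t,t')$ is the prime form of $\Sigma$ in the coordinate $t$ (see \cite[Chapter~II]{Fay}). The bidifferential $\omega(t,t')=d_td_{t'}\log((t-t')\sE)$ extends to $\Sigma\times\Sigma$. Its only pole is a double pole on the diagonal. Its periods vanish along $|t|=1$ and along the cycle $x\to x+2\pi i$. Write
\[
\log\sE(t,t')=\sum_{k,l\in\Z}e_{k,l}\,t^kt'^l,\qquad e_{k,l}=e_{l,k}.
\]

\begin{lem}\label{lem:berg}
We have $\{f,h\}=\sum_{k,l\ne0}kl\,e_{k,l}\,f^t_{|k|}h^t_{|l|}$.
\end{lem}

\begin{proof}
Let $W=(1+\cK)^{-1}h$ and $\varphi(x)=(\log\theta(x-\cdot),W)$. The function $F(x)=\varphi(x)-\varphi(x-z)$ is single-valued on $\Sigma$ cut along $|w|=1$. Near the slit, $\varphi+W_+(1/w)$ is a holomorphic function of $x$. The value of $F$ on the inner side of the cut minus its value on the outer side is
\[
\varphi(x+z)+\varphi(x-z)-\varphi|_w-\varphi|_{1/w}=\cK W+W-W_0=h-W_0 .
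\]
The residue theorem gives $dF=\oint h(t')\,\omega(\cdot,t')$. On the outer side $\oint f\,dF=(f,W)$. Hence $\langle f,h\rangle=\oint\oint_{|t|>|t'|}f(t)h(t')\,\omega(t,t')$. The polar part of $\omega$ contributes $(f,h)^t$.
\end{proof}

\begin{lem}\label{lem:mu}
We have $\langle\mu,\cL\rangle=0$ and $\langle\mu,\cL_j\rangle=\partial_z\int_1^{t_j}x(t)\,dt/t$.
\end{lem}

\begin{proof}
Let $\delta=\partial_z$ at fixed $p$ and $x$, and write $\delta(U+\log Q)=W'$. Differentiating \eqref{eq:fix} with the help of Lemma~\ref{lem:var} gives $W'=2\mu'-(\cK W)'$. So $W=2(1+\cK)^{-1}\mu$ up to a constant. The same lemma gives $2\,\delta\log t\,dx=d(W_+(1/w)-W_+(w))$. Therefore
\[
\langle\mu,f\rangle=\tfrac12(W,f)=-\tfrac12\oint f\,\delta\log t\,dx=\tfrac12\oint f\,\partial_zx(t)\,\frac{dt}t=\sum_{k\ge1}f^t_k\,\partial_zx^t_k .
\]
Only odd $k$ occur in $x$, and only even $k$ occur in $\cL$. The coefficients of $\cL_j$ are $(t_j^k-t_j^{-k})/k$.
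\end{proof}

The remaining pairings are not, on the face of it, values of the prime form. They are evaluated by means of a hidden symmetry of the $e_{k,l}$. Let $\av$ denote the average over all $2r$-th roots of unity $t$ and $t'$.

\begin{lem}\label{lem:sym}
We have $\{\cL_j,\cL\}=0$. There is a series $C$, independent of $r$, with
\[
\{\cL,\cL\}=\frac{r^2}3\Bigl(C-\av\log\sE(t,t')-\av\log\frac{\sE(t,1)\,\sE(t,-1)}{\sE(t,-t)}\Bigr).
\]
\end{lem}

\begin{proof}
By Definition~\ref{def:curve} we can write
\[
\Theta(x(t),m(t)u)=(t+t^{-1}-u-u^{-1})\,e^{\Gamma(t,u)},\qquad\Gamma(t,u)=\Gamma(t^{-1},u),
\]
with $\Gamma$ holomorphic near $|t|=|u|=1$. For general $t'$, the two zeros of $\Theta(x,v/t'^2)$ on $\Sigma$ are $t=\pm t'$. Hence
\[
d_td_{t'}\log\Theta(x,v/t'^2)=\omega(t,t')+\omega(t,-t'),
\]
because both sides have the same poles and the same two vanishing periods. For $u=t/t'^2$ we have $t+t^{-1}-u-u^{-1}=(t^2-t'^2)(1-t'^{-2})/t$. So there are functions $\varphi$ and $\eta$ of one variable with
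\begin{equation}\label{eq:star}
\log\bigl(\sE(t,t')\,\sE(t,-t')\bigr)=\Gamma(t,t/t'^2)+\varphi(t)+\eta(t').
\end{equation}
Write $\eta=\sum\eta_lt'^l$. Compare coefficients in \eqref{eq:star} and use the symmetry of $\Gamma$. For even $l\neq0$ this gives
\begin{equation}\label{eq:hidden}
e_{k,l}=e_{-k-l,l}\quad(k\ne0,-l),\qquad e_{0,l}-e_{-l,l}=\tfrac12\eta_l .
\end{equation}

The $l$-th coefficient of $\cL$ is $-r/l$ if $2r$ divides $l$, and zero otherwise. By Lemma~\ref{lem:berg},
\[
\{\cL_j,\cL\}=-r\sum_{l\in2r\Z}\operatorname{sgn}(l)\sum_ke_{k,l}(t_j^k-t_j^{-k}).
\]
By \eqref{eq:hidden}, the substitution $k\mapsto-k-l$ changes the sign of the inner sum. So it vanishes.

Likewise $\{\cL,\cL\}=r^2\sum\operatorname{sgn}(kl)e_{k,l}$, where from now on all indices lie in $2r\Z$. Put $n=-k-l$. If $kln\ne0$, then $e_{k,l}$ is symmetric in $k,l,n$ by \eqref{eq:hidden}, and $\operatorname{sgn}(kl)+\operatorname{sgn}(ln)+\operatorname{sgn}(nk)=-1$. Hence
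\begin{align*}
3\sum\operatorname{sgn}(kl)e_{k,l}&=-\sum_{k,l}e_{k,l}+e_{0,0}+2\sum_{l\ne0}(e_{0,l}-e_{-l,l})\\
&=-\av\log\sE(t,t')+e_{0,0}+\av\eta(t)-\eta_0 .
\end{align*}
Finally, put $t'=t$ and $t'=1$ in \eqref{eq:star}, subtract, and average over $t$. The terms in $\Gamma$ cancel, since $\Gamma(t,t^{-1})=\Gamma(t^{-1},t^{-1})$. We get
\[
\av\eta(t)=\eta(1)-\av\log\frac{\sE(t,1)\,\sE(t,-1)}{\sE(t,-t)}.
\]
This proves the lemma with $C=e_{0,0}+\eta(1)-\eta_0$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $r\ge1$ and $t_j=e^{\pi ij/r}$. For $1\le j\le r-1$ and $1\le i<j$ put
\begin{align*}
\sA_j&=\exp\Bigl(\frac r2\,\frac\partial{\partial z}\int_1^{t_j}x(t)\,\frac{dt}t\Bigr),\\
\sC_{ij}&=\Bigl|\frac{1-t_it_j}{t_i-t_j}\Bigr|^2\,\frac{\sE(t_i,t_j^{-1})\,\sE(t_i^{-1},t_j)}{\sE(t_i,t_j)\,\sE(t_i^{-1},t_j^{-1})},\\
\sB_r&=\sB_1^{r^2}\,\frac{(\sH\sX)^{(r^2-1)/12}}{\sE(1,-1)^{r^2/12}}\,\Bigl(2^{r-1}r^{r+1}\prod_{j=1}^{r-1}\sE(t_j,t_j^{-1})\Bigr)^{1/4}\\
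&\qquad\times\prod_{t^{2r}=t'^{2r}=1}\sE(t,t')^{1/24}\prod_{t^{2r}=1}\Bigl(\frac{\sE(t,1)\,\sE(t,-1)}{\sE(t,-t)}\Bigr)^{r/12},
\end{align*}
where all roots are taken with positive constant term.

Let $(S,H)$ be a smooth polarised surface with $b_1=0$ and $p_g>0$. Let $\cM$ be the moduli space of $H$-semistable sheaves with invariants $(r,c,c_2)$, of virtual dimension $d$, and assume that it contains no strictly semistable sheaf. Then
\[
\Ell(\cM)=r^{2-\chi}\Coeff_{p^{d/2}}\Bigl(\sH^\chi\,\sB_r^{K^2}\sum_{\ba}\prod_{j}\zeta^{ja_jc}\SW(a_j)\,\sA_j^{K\kappa_j}\prod_{i<j}\sC_{ij}^{\kappa_i\kappa_j/4}\Bigr),
\]
where $\ba$ runs over $H^2(S,\Z)^{r-1}$ and $\kappa_j=2a_j-K$.
\end{thm}

\begin{proof}
We evaluate the series of Proposition~\ref{prop:genus}. By Lemma~\ref{lem:mu}, the term $rK\langle\mu,N_\ba\rangle$ gives the factors $\sA_j^{K\kappa_j}$. By Lemma~\ref{lem:berg},
\[
\{\cL_i,\cL_j\}=\log\frac{\sE(t_i,t_j)\,\sE(t_i^{-1},t_j^{-1})}{\sE(t_i,t_j^{-1})\,\sE(t_i^{-1},t_j)} .
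\]
Together with $\beta_\ba$, the terms with $i\ne j$ give the factors $\sC_{ij}^{\kappa_i\kappa_j/4}$, and those with $i=j$ give the fourth root in $\sB_r$. The terms $\{\cL_j,\cL\}$ vanish by Lemma~\ref{lem:sym}. What remains is the $K^2$-th power of
\[
b_r=(\sH\sX)^{-1/12}\exp\bigl(-\tfrac12\{\cL,\cL\}-\tfrac12r^2\langle\mu,\mu\rangle\bigr).
\]
Let $\Pi_r$ be the second line of the formula for $\sB_r$. By Lemma~\ref{lem:sym},
\[
b_r=(\sH\sX)^{-1/12}\,\Pi_r\,\exp\bigl(-\tfrac16C-\tfrac12\langle\mu,\mu\rangle\bigr)^{r^2}.
\]
For $r=1$ we have $\Pi_1=\sE(1,-1)^{1/12}$, and $b_1=\sB_1$ by Theorem~\ref{thm:BL}. This determines the exponential, and the theorem follows.
\end{proof}

\begin{rmk}
Translation by $v\mapsto\zeta^jv$ takes the point $t_j^{-1}$ of $\Sigma$ to the point $t_j$. These are the pairs of points mentioned in the introduction, and $\sC_{ij}$ is the cross-ratio of the prime form at two such pairs.

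In rank two, the conjecture of~\cite{GK2} expresses $\sA_1$ and $\sB_2$ as infinite products. We do not carry out this conversion here. The two expressions agree up to order $p$ by direct expansion, and to all orders at $z=0$ by the corollary below.
\end{rmk}

As a check on the constants, we recover the formula of Vafa and Witten in the form conjectured in~\cite{GK1}. Let $\bar\eta(p)=\prod_{n\ge1}(1-p^n)$, $\vartheta_3=\sum_np^{n^2/2}$ and $\vartheta_4=\sum_n(-1)^np^{n^2/2}$.

\begin{cor}
For $r=2$, the virtual Euler characteristic of $\cM$ is the coefficient of $p^{d/2}$ in
\[
\frac{2^{2-\chi}}{\bar\eta(p)^{12\chi}}\Bigl(\frac{2\bar\eta(p^2)^3}{\bar\eta(p)^2}\Bigr)^{K^2}\sum_a(-1)^{ac}\SW(a)\Bigl(\frac{\vartheta_3}{\vartheta_4}\Bigr)^{K(2a-K)/2}.
\]
\end{cor}

\begin{proof}
For $r=2$ the formula for $\sB_r$ reduces to
\[
\sB_2=2\sB_1^4\bigl(\sH\sX\,\Pi/\sE(1,-1)\bigr)^{1/4},\qquad\Pi=\textstyle\prod_{\pm,\pm}\sE(\pm1,\pm i).
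\]
Let $z\to0$. Then $\sH\to\bar\eta(p)^{-12}$ and $\sB_1\to\bar\eta(p)$. Put $u=\log v$, and let $\vartheta_k(u)$ be Jacobi's theta functions of nome $p^{1/2}$. In the limit the equation of $\Sigma$ is $x/z=Z(u):=\vartheta_4'(u)/\vartheta_4(u)$. By the addition formula for $Z$, the prime form tends to $\vartheta_1(u-u')/\vartheta_1'$ in the coordinate $u$.

The points $t=\mp i$ are $u=0$ and $u=\pi i$. Hence $\log\sA_1$ tends to $\frac12\int_0^{\pi i}Z\,du=\frac12\log(\vartheta_3/\vartheta_4)$.

The points $t=\pm1$ are the zeros $\pm u_0$ of $Z'$. Writing $\doteq$ for equality up to a numerical factor, we have
\[
Z'(u)\doteq\frac{\vartheta_1'^2\,\vartheta_1(u-u_0)\,\vartheta_1(u+u_0)}{\vartheta_4(u)^2\,\vartheta_4(u_0)^2},\qquad Z'(0)-Z'(\pi i)\doteq\vartheta_2^4 .
\]
Also $2\,d\log t/du=1-Z'(u)/Z'(\tilde u)$, where $\tilde u$ corresponds to $1/t$. It follows that
\[
p^{1/2}\sX\doteq\frac{\vartheta_1'^3\,\vartheta_1(2u_0)}{\vartheta_4(u_0)^4},\qquad\sE(1,-1)\doteq\frac{\vartheta_1(2u_0)}{\vartheta_1'},\qquad\Pi\doteq\frac{\vartheta_2^8\vartheta_3^2\vartheta_4^2\,\vartheta_4(u_0)^4}{\vartheta_1'^8}.
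\]
So $\sX\Pi/\sE(1,-1)\doteq p^{-1/2}\vartheta_2^6/\vartheta_1'^2$. This series has constant term $1$, so it equals $(\bar\eta(p^2)/\bar\eta(p))^{12}$. Hence $\sB_2$ tends to $2\bar\eta(p^2)^3/\bar\eta(p)^2$.
\end{proof}

\end{document}
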